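\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{define}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\v}{\mathrm{v}}
\newcommand{\w}{\mathrm{w}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\TC}{\mathbb{T}^{\mathbb{C}}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Rb}{\mathbf{R}}
\newcommand{\Nb}{\mathbf{N}}
\newcommand{\Eb}{\mathbf{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}^{1,\T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Xo}{X^\circ}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\osc}{\operatorname{osc}}
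\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Weighted cscK metrics on klt pairs]{Weighted cscK metrics on klt pairs:\\ existence, uniqueness and coercivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact K\"ahler klt pair carries a weighted cscK metric in a given class if and only if the weighted Mabuchi energy is coercive modulo automorphisms. The weights are arbitrary, and nothing is assumed about a resolution of the singularities. We also show that these metrics are exactly the finite energy minimizers, and that they are unique up to automorphisms.

As applications we obtain the weighted uniform Yau--Tian--Donaldson correspondence for polarized klt varieties, and the openness of existence with respect to the weights.
\end{abstract}

\maketitle
\tableofcontents

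\section{Introduction}

Let $(X,B)$ be a compact connected K\"ahler klt pair of dimension $n$, with $B$ an effective $\mathbb Q$-divisor, and set $\Xo:=X_{\rm reg}\setminus \operatorname{supp}B$. Let $\pi:Y\to X$ be a functorial log resolution, so that $\Aut^0(X,B)$ acts on $Y$. We write $\Aut_\red(X,B)$ for the identity component of the subgroup acting trivially on the Albanese torus of $Y$. Fix a compact torus $\T\subset\Aut_\red(X,B)$ with Lie algebra $\mathfrak t$, an invariant K\"ahler form $\omega_0$ on $X$, and a moment map $\mu_0$ with image $P\subset\mathfrak t^*$. For an invariant potential $\f$ we put
\[
\omega_\f:=\omega_0+dd^c\f,\qquad \mu_\f:=\mu_0+d^c\f,\qquad dd^c=2i\partial\bar\partial .
\]
A smooth invariant hermitian metric on $K_X+B$ determines a volume form $\nu$ on $\Xo$, the \emph{adapted measure}.

Given weights $\v\in C^\infty(P,\R_{>0})$ and $\w\in C^\infty(P,\R)$, let $\Scal_\v$ be the weighted scalar curvature of Lahdili \cite{La19}; a formula is recalled in \eqref{scal}.

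\begin{define}\label{d:csck}
Let $\f$ be a bounded $\T$-invariant $\omega_0$-psh function. We call $\omega_\f$ a \emph{$(\v,\w)$-cscK metric} if it is a smooth K\"ahler metric on $\Xo$, the function $\log(\omega_\f^n/\nu)$ is bounded, and
\begin{equation}\label{wcsck}
\Scal_\v(\omega_\f)=\w(\mu_\f)\quad\text{on }\Xo .
\end{equation}
\end{define}

The condition on the volume form prescribes the cone angles along $B$. It is void when $X$ is smooth and $B=0$. The following problems are special cases of \eqref{wcsck}, see \cite{La19,AJL}:
\begin{enumerate}
\item[(a)] cscK and extremal metrics, for $\v=1$ and $\w$ constant or affine;
\item[(b)] K\"ahler--Ricci solitons and, more generally, $\v$-solitons;
\item[(c)] extremal Sasaki structures and conformally K\"ahler Einstein--Maxwell metrics. Here $\v$ is a negative power of an affine function, so it is log-convex.
\end{enumerate}

Let $(\cE,d_1)$ be the space of invariant $\omega_0$-psh functions of finite energy. Let $\K\subset\cE$ consist of those for which $\omega_\f^n/\nu$ is smooth and positive on $Y$. When $X$ is smooth and $B=0$, this is the usual space of invariant K\"ahler potentials. The weighted Mabuchi energy $\M_{\v,\w}:\cE\to\R\cup\{+\infty\}$ is defined in Section \ref{s:mab}. If $\G\subset\Aut^0(X,B)$ is a connected subgroup commuting with $\T$, we say that $\M_{\v,\w}$ is \emph{$\G$-coercive} if there are $\lambda,C>0$ with
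\[
\M_{\v,\w}(\f)\ge\lambda\inf_{\gamma\in\G}d_1(0,\gamma\cdot\f)-C\qquad\text{for all }\f\in\K .
\]
Here $\gamma\cdot\f$ is the potential of $\gamma^*\omega_\f$ whose Monge--Amp\`ere energy vanishes. Our first result is the following.

\begin{theorem}\label{t:exi}
Let $\v>0$ and $\w$ be any smooth weights. If $\M_{\v,\w}$ is $\G$-coercive for some $\G$ as above, for instance for $\G=\TC$, then $[\omega_0]$ contains a $(\v,\w)$-cscK metric.
\end{theorem}

For $X$ smooth, $B=0$, $\G=\TC$ and $\v$ log-concave, this is the main theorem of Di Nezza--Jubert--Lahdili \cite{DJL2}. That theorem extends the work of Chen--Cheng \cite{CC1,CC2}, and its weighted extremal case is also due to Han--Liu \cite{HL}. Jubert--Pan \cite{JP} recently removed log-concavity on smooth manifolds. On singular varieties, existence was proved by Pan--T\^o--Trusiani \cite{PTT} for cscK metrics on smoothable varieties. Pan--T\^o \cite{PT}, building on Boucksom--Jonsson--Trusiani \cite{BJT}, treated log-concave weights when $X$ has a resolution of Fano type. Very recently Liu \cite{Liu} constructed a minimizing cscK metric ($\v=1$, $\w$ constant, $B=0$) on any polarized klt variety with coercive Mabuchi energy. Theorem \ref{t:exi} requires no condition on the weights, the resolution or the K\"ahler class, and it allows a boundary.

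Our second result contains the converse. Let $\Aut^\T$ be the identity component of the centralizer of $\T$ in $\Aut_\red(X,B)$.

\begin{theorem}\label{t:main}
Let $\v>0$ and $\w$ be any smooth weights.
\begin{enumerate}
\item[(i)] A function $\f\in\cE$ minimizes $\M_{\v,\w}$ if and only if $\omega_\f$ is a $(\v,\w)$-cscK metric.
\item[(ii)] Any two $(\v,\w)$-cscK metrics in $[\omega_0]$ differ by an element of $\Aut^\T$.
\item[(iii)] There is a $(\v,\w)$-cscK metric in $[\omega_0]$ if and only if $\M_{\v,\w}$ is $\Aut^\T$-coercive.
\end{enumerate}
If $\T$ is a maximal torus of $\Aut_\red(X,B)$, then (ii) and (iii) hold with $\TC$ in place of $\Aut^\T$.
\end{theorem}

For smooth manifolds these statements go back to \cite{BB,DR,BDL,CC2} and, with weights, to \cite{La23,AJL,BJ,JP}. As far as we know, on general klt varieties the regularity of all minimizers, the uniqueness, and the implication from existence to coercivity are new even for cscK metrics. We do not know whether, for $B=0$, the bound on the volume form in Definition \ref{d:csck} follows from the other conditions.

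\smallskip

As in \cite{Liu}, we work on $Y$, where we perturb the class and the measure $\nu$ but not the Ricci form of $\nu$, and we replace the continuity method by a fixed point theorem. The perturbed energies need not be convex. Our main tool is a slope inequality (Proposition \ref{p:slope}), which says that the defect of convexity disappears in the limit. It uses the equation only on compact subsets of $\Xo$. We prove it along $\e$-geodesics, as in \cite{CLP}, but with a volume form adapted to the geodesic, and we truncate the entropy in the spirit of \cite{BB}. To reach a \emph{prescribed} minimizer we solve
\[
\Scal_\v(\omega_\f)-\w(\mu_\f)=\delta\tanh(\dot\f/\delta),
\]
where $\dot\f$ is the terminal velocity of the geodesic from a fixed potential to $\f$. This is a bounded variant of the proximal equation, which Hisamoto \cite{Hi} treats by degree theory in his work on the Calabi functional. The regularity of all minimizers then shows that a geodesic between two of them is smooth on $\Xo$, and this gives uniqueness.

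\subsubsection*{Yau--Tian--Donaldson correspondence for klt varieties}
Together with the work of Fang--Han--Xia \cite{FHX}, Theorem \ref{t:main} gives:

\begin{corollary}\label{c:ytd}
Let $(X,\mathcal L)$ be a polarized klt variety and $\T\subset\Aut_\red(X)$ a maximal torus. For any weights $\v>0$ and $\w$, the class $c_1(\mathcal L)$ contains a $(\v,\w)$-cscK metric if and only if $(X,\mathcal L)$ is $(\v,\w)$-weighted $\TC$-uniformly K-stable.
\end{corollary}

In \cite{FHX} existence is deduced from stability for log-concave $\v$, extremal $\w$ and singularities of Fano type. The converse is not obtained there.

\subsubsection*{Variation of the weights}
Let $\mathcal F$ be the set of pairs $(\v,\w)$, $\v>0$, such that $\M_{\v,\w}$ is invariant under $\TC$ and under adding constants. This is the vanishing of the weighted Futaki invariant.

\begin{corollary}\label{c:open}
Let $\T$ be maximal. The pairs $(\v,\w)$ for which $[\omega_0]$ contains a $(\v,\w)$-cscK metric form an open subset of $\mathcal F$ in the $C^1\times C^0$ topology.
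\end{corollary}

The smooth log-concave case is in \cite{DJL2}.

\subsection{Organisation of the paper}
Section \ref{s:mab} sets up the energy and its perturbations. The a priori estimates are proved in Section \ref{s:esti}, and the slope inequality in Section \ref{s:slope}. We solve the penalized equation in Section \ref{s:degree}, and prove the two theorems in Section \ref{s:proof}. The corollaries are proved in Section \ref{s:app}.

\section{The weighted Mabuchi energy of a klt pair}\label{s:mab}

\subsection{The perturbed data}
We pull everything back to $Y$ and identify $\Xo$ with $Y\setminus E$, where $E=\sum E_i$ has simple normal crossings. Write $K_Y=\pi^*(K_X+B)+\sum a_iE_i$. Then $a_i>-1$, and $a_i>0$ only if $E_i$ is exceptional. Let $s_i$ be the canonical section of $\mathcal O(E_i)$. Choose invariant metrics with $|s_i|\le1$, with curvature forms $\theta_i$ (so $\theta_i=-dd^c\log|s_i|^2$ on $\Xo$), and numbers $e_i>0$ such that $\omega_Y:=\omega_0-\sum e_i\theta_i$ is K\"ahler. The function $\sigma:=\sum e_i\log|s_i|^2\le0$ is $\omega_0$-psh, tends to $-\infty$ along $E$, and satisfies
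\[
\omega_0+dd^c\sigma=\omega_Y\quad\text{on }\Xo .
\]
We have $\nu=\prod|s_i|^{2a_i}dV$ for a smooth volume form $dV$. The form $\rho:=-dd^c\log\nu$ extends smoothly to $X$, so $\pm\rho\le A\omega_0$ for some $A\ge1$. Since $\TC$ preserves each $E_i$, the functions $d^c\log|s_i|^2(\xi)$, $\xi\in\mathfrak t$, are smooth on $Y$. Hence so is the moment map $\mu_\rho:=-d^c\log\nu$ of $\rho$.

For small $\e>0$ set
\[
\omega_\e:=\omega_0+\e\omega_Y,\qquad \nu_\e:=\prod(|s_i|^2+\e)^{a_i}dV,\qquad\rho_\e:=-dd^c\log\nu_\e .
\]
We give $\omega_\e$ the moment map $\mu_0+\e\mu_Y$, and extend $\v>0$ and $\w$ smoothly to a neighbourhood of $P$. Let $\K_\e$ be the space of smooth invariant $\omega_\e$-K\"ahler potentials. For $\f\in\K_\e$, the symbols $\omega_\f$ and $\mu_\f$ refer to $\omega_\e$. All functions below are $\T$-invariant. Along a sequence $\e_j\to0$ we write $\omega_j,\nu_j,\K_j$, and so on.

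We use the following standard results, in which the constants do not depend on $\e$.
\begin{enumerate}
\item[(P1)] The densities of the $\nu_\e$ are bounded in $L^p(dV)$ for some $p>1$. There is $\alpha>0$ such that the same holds for $e^{-\alpha u}\nu_\e$, for all $\omega_\e$-psh $u$ with $\sup u=0$. If $u'\in\K_\e$ and $\omega_{u'}^n\le C_0e^{-\alpha u}\nu_\e$, then $\osc u'\le C(C_0)$ \cite{EGZ,DP}.
\item[(P2)] (Chern--Levine--Nirenberg \cite{GZ}.) The integral of $-\sigma$ against mixed Monge--Amp\`ere measures of uniformly bounded $C\omega_Y$-psh functions is uniformly bounded. So these measures have uniformly small mass near $E$.
\item[(P3)] Each $\psi\in\K$ is bounded, and $\omega_\psi$ is a smooth K\"ahler metric on $\Xo$. If $\omega_\psi^n=f\nu$, the solutions $\psi_\e\in\K_\e$ of $\omega_{\psi_\e}^n={\rm const}\cdot f\nu_\e$, $\sup\psi_\e=\sup\psi$, are uniformly bounded and converge to $\psi$ in $C^\infty_{\rm loc}(\Xo)$ \cite{EGZ,Pa,BBEGZ}.
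\item[(P4)] $(\cE,d_1)$ is complete, psh geodesics are $d_1$-geodesics, and they depend continuously on their endpoints. Up to constants depending only on $n$, the distance $d_1(\f,\psi)$ is comparable to $\int|\f-\psi|(\omega_\f^n+\omega_\psi^n)$. The same holds in the class $[\omega_\e]$, where moreover $d_1(\psi,\f)=\int|\dot\f|\,\omega_\f^n$ for $\psi,\f\in\K_\e$. Here $\dot\f$ is the velocity at $t=1$ of the geodesic from $\psi$ to $\f$ \cite{Da15,Da17,DG}.
\item[(P5)] Put $D(\f,\psi):=\int|\f-\psi|(\omega_0+\omega_\f+\omega_\psi)^n$. On bounded subsets of $\cE$, $D(\f,\psi)\to0$ uniformly as $d_1(\f,\psi)\to0$, and $D(\f,0)\le C(1+d_1(0,\f))$. A bounded subset on which the entropy of $\omega_\f^n$ relative to $\nu$ is bounded is relatively compact \cite{BBGZ,BBEGZ}.
\end{enumerate}

\subsection{Weighted operators}
Let $\f\in\K_\e$. Norms, gradients, the trace $\Lambda_\f$ and $\Delta_\f=\Lambda_\f dd^c$ refer to $\omega_\f$, and a subscript $Y$ refers to $\omega_Y$. Fix a basis $(\xi_a)$ of $\mathfrak t$ and write $\mu=\mu_\f=(\mu^a)$, so that $d^cf(\xi_a)=\la d\mu^a,df\ra$. Let $l_a,l_{ab}$ be the derivatives of $\log\v$, evaluated at $\mu$. For a closed invariant $(1,1)$-form $\theta$ with moment map $\mu_\theta$, set
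\[
\Lambda_{\f,\v}\theta:=\Lambda_\f\theta+\sum l_a\mu_\theta^a,\qquad Lf:=\Lambda_{\f,\v}dd^cf,\qquad m:=\v(\mu)\,\omega_\f^n=:e^F\nu_\e .
\]
Then $\int f_1Lf_2\,dm=-\int\la df_1,df_2\ra dm$, and a variation $\dot\f$ changes $m$ by $(L\dot\f)\,m$. Moment maps of elements of $\K_\e$ are uniformly bounded, so
\begin{equation}\label{Lu}
Lu=\Lambda_\f(\omega_u-\omega_\e)+O(1)\quad(u\in\K_\e),\qquad L\f=\tilde\v(\mu)-\Lambda_{\f,\v}\omega_\e,
\end{equation}
where $\tilde\v(x)=n+\la d\log\v(x),x\ra$. We use the same notation on $\Xo$ when $\e=0$. In that case \cite[Section 3]{DJL1}
\begin{equation}\label{scal}
\Scal_\v(\omega_\f)=\v(\mu)\,(\Lambda_{\f,\v}\rho-LF).
\end{equation}

Let $\nabla^\pm df$ be the $J$-invariant and $J$-anti-invariant parts of the Hessian. We have $dd^cf(V,JV)=2\nabla^+df(V,V)$ and $\nabla^-d\mu^a=0$. So the Bochner formula for the drift Laplacian $L$ reads, with $V=\nabla f$,
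\begin{equation}\label{bochner}
L|df|^2=2|\nabla df|^2+2\la df,dLf\ra+(\rho_\e-dd^cF)(V,JV)-\sum l_{ab}\la d\mu^a,df\ra\la d\mu^b,df\ra .
\end{equation}

\subsection{The energy and its approximations}
We say that a functional on $\K_\e$ has \emph{gradient} $\Gamma$ if its differential is $u\mapsto\int u\,\Gamma\,dm$. The entropy $\Ent_\e(\f):=\int F\,dm$ is uniformly bounded below and has gradient $LF$. By \cite{La19} there is a functional $\Rb_\e$ with $\Rb_\e(0)=0$ and gradient $(\w/\v)(\mu)-\Lambda_{\f,\v}\rho$. We set $\M_\e:=\Ent_\e+\Rb_\e$. Integrating along a segment and using $\pm\rho\le A\omega_\e$, we get
\begin{equation}\label{RLip}
|\Rb_\e(\f)-\Rb_\e(\psi)|\le C(\|\v\|_{C^1}+\|\w\|_{C^0})\int|\f-\psi|\,(\omega_\e+\omega_\f+\omega_\psi)^n .
\end{equation}

For $\psi\in\K$, (P2) and (P3) show that $\Rb_\e(\psi_\e)$, written as an integral along $t\mapsto t\psi_\e$, converges to the corresponding integral over $\Xo$. We call the limit $\Rb(\psi)$. Inequality \eqref{RLip} passes to the limit. By (P5), $\Rb$ extends continuously to the closure of $\K$, and
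\begin{equation}\label{Rlin}
|\Rb(\f)|\le C(\|\v\|_{C^1}+\|\w\|_{C^0})(1+d_1(0,\f)).
\end{equation}

For $\f\in\cE$, the map $\mu_\f$ is defined almost everywhere and takes values in $P$. If $\omega_\f^n$ is absolutely continuous, we define $m$, $F$ and $\Ent(\f)=\int F\,dm$ as above. Otherwise we put $\Ent(\f)=+\infty$. This is finite, or bounded, exactly when the unweighted entropy is. The \emph{weighted Mabuchi energy} is
\[
\M=\M_{\v,\w}:=\Ent+\Rb,
\]
with $\M=+\infty$ where $\Ent=+\infty$. It is well defined by Lemma \ref{l:M}(i) below. For $B=0$ it is the Chen--Tian expression used in \cite{BJT,PT}. The integral $\int(\v\log\v)(\mu_\f)\omega_\f^n$ does not depend on $\f$, by \cite{La19} and approximation. Hence
\begin{equation}\label{linear}
(\v,\w)\mapsto\M_{\v,\w}\quad\text{is linear up to additive constants.}
\end{equation}

A sequence $\f_j\in\K_j$ \emph{converges tamely} to $\f$ if it is uniformly bounded and converges to $\f$ locally uniformly on $\Xo$. It is \emph{admissible} if in addition the functions $F_j$ are uniformly bounded and the convergence holds in $C^3_{\rm loc}(\Xo)$. The sequences in (P3) are admissible. By Bedford--Taylor theory and (P2), mixed Monge--Amp\`ere measures, and integrals such as the one in \eqref{RLip}, converge along tame sequences.

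\begin{lemma}\label{l:M}
\begin{enumerate}
\item[(i)] If $\Ent(\f)<\infty$, there are $\psi_k\in\K$ with $d_1(\psi_k,\f)\to0$ and $\Ent(\psi_k)\to\Ent(\f)$. Hence $\M(\psi_k)\to\M(\f)$.
\item[(ii)] $\M$ is lower semicontinuous, and the sets $\{\M\le C,\ d_1(0,\cdot)\le C\}$ are compact.
\item[(iii)] If $\f_j\to\f$ tamely, then $\liminf\M_j(\f_j)\ge\M(\f)$. If the sequence is admissible, then $\Ent_j(\f_j)\to\Ent(\f)$ and $\M_j(\f_j)\to\M(\f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use repeatedly that $L^1$ convergence of quasi-psh functions implies $L^1$ convergence of their gradients. So the moment maps converge in measure.

(i) Write $\omega_\f^n=f\nu$. Approximate $f$ in $L\log L(\nu)$ by smooth positive invariant functions $f_k$ of the same mass, and solve $\omega_{\psi_k}^n=f_k\nu$ with $\sup\psi_k=\sup\f$. By compactness \cite[Theorem 2.17]{BBEGZ} and uniqueness for the Monge--Amp\`ere equation, $\psi_k\to\f$. The weighted entropies converge by uniform integrability.

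(ii), (iii) Consider a $d_1$-convergent or a tame sequence along which the energy is bounded above. The terms $\Rb$ are bounded, so the entropies are bounded and the densities of $\omega_{\f_j}^n$ are uniformly integrable. Since $\omega_{\f_j}^n\to\omega_\f^n$ weakly and $\v(\mu_{\f_j})\to\v(\mu_\f)$ in measure, $m_j\to m$ weakly. Relative entropy is jointly lower semicontinuous in its two arguments, so the lower limit of the entropies is at least $\Ent(\f)$. With \eqref{Rlin} and (P5), this gives (ii).

In the tame case, \eqref{RLip} gives for every $\psi\in\K$
\[
\limsup|\Rb_j(\f_j)-\Rb(\f)|\le C\,D(\f,\psi)+|\Rb(\psi)-\Rb(\f)|.
\]
The right side is arbitrarily small by (i). For admissible sequences the entropies converge by dominated convergence.
\end{proof}

We have $\Rb_\e(\f+a)=\Rb_\e(\f)-a\,\kappa_\e$ for $a\in\R$, where $\kappa_\e:=\int(\Lambda_{\f,\v}\rho-(\w/\v)(\mu))\,dm$ does not depend on $\f$ and has a limit $\kappa_0$ as $\e\to0$.

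\begin{lemma}\label{l:inv}
If $\M$ is bounded below, then $\kappa_0=0$, and $\M$ is invariant under every connected group $\G\subset\Aut^0(X,B)$ that commutes with $\T$.
\end{lemma}

\begin{proof}
The first claim follows from $\M(\f+a)=\M(\f)-a\kappa_0$. Let $\gamma\in\G$. Write $\gamma^*\nu=e^h\nu$, $\gamma^*\nu_\e=e^{h_\e}\nu_\e$ and $\gamma^*\omega_\e=\omega_\e+dd^ck_\e$, with $k_\e$ affine in $\e$. The functions $h_\e$ are uniformly bounded, and tend to $h\in C^\infty(Y)$ locally uniformly on $\Xo$.

For $\f\in\K_\e$ put $\f'=\gamma^*\f+k_\e$. Then $\mu_{\f'}=\gamma^*\mu_\f$, because the two sides differ by a constant and agree on the fixed points of $\T$. Hence $\Ent_\e(\f')-\Ent_\e(\f)=\int h_\e\,dm_{\f'}$. Since $\gamma^*\rho=\rho-dd^ch$, the difference $\Rb_\e(\f')-\Rb_\e(\f)$ has gradient $-Lh$ as a function of $\f'$. Therefore
\[
\M_\e(\f')-\M_\e(\f)=\int(h_\e-h)\,dm_{\f'}+{\rm const}.
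\]
Apply this to the sequences in (P3). We find that $\M(\gamma\cdot\psi)-\M(\psi)$ does not depend on $\psi\in\K$. It thus defines a homomorphism $\G\to\R$, which is bounded below and hence zero. Lemma \ref{l:M}(i),(ii) extends the invariance to $\cE$.
\end{proof}

\section{Estimates for a weighted cscK type inequality}\label{s:esti}

The equations of Section \ref{s:degree} have a right side that is only known to be bounded. We therefore prove the estimates in the following form.

\begin{theorem}\label{t:esti}
Let $\f\in\K_\e$ satisfy $\sup\f=0$ and
\begin{equation}\label{hyp}
\Ent_\e(\f)\le K,\qquad |LF|\le K(1+\Lambda_\f\omega_\e).
\end{equation}
Then $|\f|+|F|\le C$ on $Y$. For every compact $Z\subset\Xo$ and every $p<\infty$,
\[
\omega_\f\ge C_{Z,p}^{-1}\,\omega_Y\ \text{ on }Z,\qquad\|\f\|_{C^{3,1/2}(Z)}+\|F\|_{W^{2,p}(Z)}\le C_{Z,p}.
\]
The constants do not depend on $\e$ or $\f$, and depend on $\v$ only through $\|\log\v\|_{C^2}$. If they are allowed to depend on $\e$, one can take $Z=Y$.
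\end{theorem}

The scheme is that of Chen--Cheng \cite{CC1,CC2}; compare \cite{DJL1,PT,Liu}. The last assertion follows from the same proof with $\sigma=0$ and with $\omega_\e$ in place of $\omega_Y$.

\subsection{Uniform estimates}

\begin{prop}
Under \eqref{hyp}, the functions $\f$ and $F$ are uniformly bounded.
\end{prop}

\begin{proof}
By Yau's theorem \cite{Yau}, there are $\psi,u\in\K_\e$ with supremum zero such that
\[
\omega_\psi^n=\beta^{-1}\sqrt{1+F^2}\,\omega_\f^n,\qquad\omega_u^n=\beta'e^{-\alpha\f}\nu_\e ,
\]
for constants $\beta,\beta'$. The entropy bound gives $1\le\beta\le C$. By (P1), $C^{-1}\le\beta'\le C$ and $u$ is bounded.

Let $\delta\in(0,1)$. At a minimum of $\f-\delta\psi-(1-\delta)u$ we have $\omega_\f\ge\delta\omega_\psi+(1-\delta)\omega_u$. At that point, $\omega_\f^n\ge\delta^n\omega_\psi^n$ bounds $|F|$, and then $\omega_\f^n\ge(1-\delta)^n\omega_u^n$ bounds $-\f$. Since $\psi,u\le0$, we conclude that
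\begin{equation}\label{phipsi}
\f\ge\delta\psi-C_\delta\quad\text{on }Y .
\end{equation}

Set $K'=K+1$. At a maximum of $F+\delta\psi-K'\f$, \eqref{Lu} and \eqref{hyp} give $\delta\Lambda_\f\omega_\psi\le C$. The arithmetic-geometric mean inequality then bounds $F$ at that point. By \eqref{phipsi}, applied with $\delta/K'$, we have $\delta\psi-K'\f\le C_\delta$. Hence $F\le C_\delta-\delta\psi$ on $Y$. For $\delta\le\alpha/2$, both $\omega_\f^n$ and $\omega_\psi^n$ are thus at most $Ce^{-\alpha\psi}\nu_\e$. By (P1), $\f$ and $\psi$ are bounded, and so $F\le C$.

Finally, at a minimum of $F+K'\f-u$ we get $\Lambda_\f\omega_u\le C$. So $\omega_\f^n\ge C^{-1}\omega_u^n\ge C^{-1}\nu_\e$ at that point, and $F\ge-C$ on $Y$.
\end{proof}

\subsection{Integral bounds for the Laplacian}
Set $\tau:=\Lambda_Y\omega_\f$ and $\Lambda:=\Lambda_\f\omega_Y$. Note that $|df|_Y^2\le\tau|df|^2$ and $\tau^{-1}\le\Lambda$. Write $\nu_\e=e^{f^+-f^-}\omega_Y^n$, where
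\[
f^\pm\le C,\qquad dd^cf^\pm\ge-C\omega_Y,\qquad|d^cf^\pm(\xi_a)|\le C .
\]
For this, collect in $f^\pm$ the terms $|a_i|\log(|s_i|^2+\e)$ with $\pm a_i>0$, and add $\log(dV/\omega_Y^n)$ to $f^+$.

\begin{prop}\label{p:Lp}
For all $p\ge1$ and all compact $Z\subset\Xo$, the functions $\tau$ and $\Lambda$ are uniformly bounded in $L^p(Z)$.
\end{prop}

\begin{proof}
The Aubin--Yau inequality gives $\Delta_\f\log\tau\ge\tau^{-1}\Delta_Y\log(\omega_\f^n/\omega_Y^n)-C\Lambda$. The Lie derivative of $\omega_\f$ along $J\xi_a$ is $-dd^c\mu^a$. It follows that
\[
d^c\tau(\xi_a)=\Delta_Y\mu^a+O(\tau),\qquad L\mu^a=\la dF,d\mu^a\ra+O(1).
\]
Also $\Delta_Y\log\v(\mu)=\sum l_a\Delta_Y\mu^a+\sum l_{ab}\la d\mu^a,d\mu^b\ra_Y$. The first sum cancels the drift term of $L\log\tau$, up to a bounded error, and we obtain
\begin{equation}\label{AY}
L\log\tau\ge\tau^{-1}\Delta_Y(F+f^+-f^-)-C|d\mu|^2-C(1+\Lambda).
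\end{equation}
As in \cite{Pa}, we use $\tau^{-1}\Delta_Yf^+\ge-C\Lambda$ and $\tau^{-1}\Delta_Yf^-\le\Delta_\f f^-+C\Lambda$.

The term $|d\mu|^2$ is absorbed by adding $|\mu|^2$ to the test function, a possibility pointed out in the introduction of \cite{JP}. Indeed,
\[
L|\mu|^2\ge|d\mu|^2-C|dF|^2-C,\qquad L(F^2)\ge2|dF|^2-C(1+\Lambda).
\]
So we can fix $S=C_1|\mu|^2+C_2F^2$ such that
\[
L(\log\tau+f^-+S)\ge\tau^{-1}\Delta_YF+|d\mu|^2+|dF|^2-C(1+\Lambda).
\]
On $\Xo$ we have $L(\sigma-\f)\ge\Lambda-C$ and $\Delta_Y(\sigma-\f)\ge-\tau$. For constants $k,\gamma\ge1$, set
\[
Q:=\log\tau+f^-+S+k(\sigma-\f)-\gamma F,\qquad Q_0:=f^++k(\sigma-\f)-\gamma F .
\]
Then
\begin{equation}\label{LQ}
LQ\ge\tau^{-1}\Delta_YF+|d\mu|^2+|dF|^2+(k-C\gamma)\Lambda-C(k+\gamma).
\end{equation}

We integrate this against $e^{pQ}dm$. For large $k$ the factor $e^{k\sigma}$ vanishes to high order along $E$, so integration by parts is allowed. We have $e^{pQ}\tau^{-1}dm=e^\Psi\omega_Y^n$ with $\Psi=(p-1)Q+S+F+Q_0$. Moreover $\gamma\Delta_YF\ge-C-k\tau-\Delta_YQ_0$, and
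\[
-\int e^\Psi\Delta_YQ_0\;\omega_Y^n=\int e^\Psi\la d\Psi,dQ_0\ra_Y\,\omega_Y^n\ge-\frac14\int e^\Psi|d(\Psi-Q_0)|_Y^2\,\omega_Y^n .
\]
Therefore
\[
\int e^{pQ}\tau^{-1}\Delta_YF\,dm\ge-\frac1\gamma\int e^{pQ}\big(p^2|dQ|^2+C|d\mu|^2+C|dF|^2+C\Lambda+k\big)dm .
\]
The left side of \eqref{LQ} integrates to $-p\int e^{pQ}|dQ|^2dm$. Choose $\gamma\ge\max(p,C)$, and then $k$ large. We obtain $\int e^{pQ}(\Lambda-C_p)\,dm\le0$.

Now $\tau\le n(\omega_\f^n/\omega_Y^n)\Lambda^{n-1}\le Ce^{-f^-}\Lambda^{n-1}$. So $e^Q$ is bounded on $\{\Lambda\le C_p+1\}$, and it follows that $\int e^{pQ}dm$ is bounded. On $Z$, the function $e^Q$ is comparable to $\tau$, the measure $m$ is comparable to $\omega_Y^n$, and $\Lambda\le C\tau^{n-1}$. This proves the proposition.
\end{proof}

\subsection{Gradient and higher order estimates}

\begin{proof}[End of the proof of Theorem \ref{t:esti}]
We work on a ball relatively compact in $\Xo$, where $f^\pm$ and $\rho_\e$ are uniformly smooth. Put $N:=1+\tau+\Lambda$, so that $|LF|+|d\mu|^2\le CN$. With $V=\nabla F$ we have
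\begin{align*}
\la dF,d|dF|^2\ra&=dd^cF(V,JV)+2\nabla^-dF(V,V),\\
0&\le2|\nabla^-dF|^2+2\nabla^-dF(V,V)+\tfrac14|V|^4 .
\end{align*}
So \eqref{bochner} gives
\[
e^{-F/2}L(e^{F/2}|dF|^2)\ge2|\nabla^+dF|^2+2\la dF,dLF\ra-CN|dF|^2 .
\]
By \eqref{AY}, $L\tau\ge-C\tau|\nabla^+dF|-CN\tau$. Hence $U:=e^{F/2}|dF|^2+\tau+1$ satisfies
\[
LU\ge2e^{F/2}\la dF,dLF\ra-CNU .
\]
Multiply by $\eta^2U^{k-1}$, where $\eta$ is a cutoff function and $k\ge2$. Integrate by parts on the left, and also in the term containing $dLF$. Using $|LF|\le CN$, $|dF|+|dF|^2\le CU$ and Young's inequality, we get
\[
\int|d(\eta U^{k/2})|^2dm\le Ck^2\int N^2(\eta^2+|d\eta|_Y^2)\,U^k\,\omega_Y^n .
\]

Fix $r<2$ with $r^*:=2nr/(2n-r)>2$, and fix $r'\in(2,r^*)$. By Proposition \ref{p:Lp}, $N$ is bounded in every $L^q$. H\"older's inequality and the Sobolev inequality of $\omega_Y$ then yield
\[
\|\eta U^{k/2}\|_{L^{r^*}}\le Ck\,\|\eta\|_{C^1}\|U^{k/2}\|_{L^{r'}(\operatorname{supp}\eta)} .
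\]
Moser iteration bounds $U$ on a smaller ball by its $L^1$ norm. That norm is bounded, since
\[
\int_Y|dF|^2dm=-\int_YF\,LF\,dm\le C\int_Y(1+\Lambda_\f\omega_\e)\,dm\le C .
\]

Thus $\omega_\f$ is locally uniformly equivalent to $\omega_Y$, and $F$ and $\mu$ are locally uniformly Lipschitz. The equation $\omega_\f^n=e^F\nu_\e/\v(\mu)$ has a Lipschitz right side, so $\f$ is locally bounded in a H\"older space $C^{2,\alpha'}$ by \cite{Wa}. The Calder\'on--Zygmund estimates for $L$ bound $F$ in $W^{2,p}$. The Schauder estimates then bound $\f$ in $C^{3,1/2}$.
\end{proof}

\section{Convexity and the slope inequality}\label{s:slope}

Let $\Eb_\v$ be the functional on $\K_\e$ with gradient $1$ and $\Eb_\v(0)=0$. The functional $\Eb_\v(\f)-\int\f\,dm$ has gradient $-L\f$. It is nonnegative, since its derivative along $t\mapsto t\f$ is $t\int|d\f|^2dm$. For $s\in[0,1]$ we set
\[
\Nb_\e:=\Ent_\e+A\Big(\Eb_\v(\f)-\int\f\,dm\Big)\ge\Ent_\e,\qquad\M_\e^s:=s\M_\e+(1-s)\Nb_\e .
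\]
The gradient of $\M_\e^s$ is
\begin{equation}\label{grad}
\Gamma^s_\e=LF-(1-s)AL\f-s\big(\Lambda_{\f,\v}\rho-(\w/\v)(\mu)\big).
\end{equation}
The aim of this section is the following result.

\begin{prop}\label{p:slope}
Let $(\f_j)$ and $(\psi_j)$ be admissible sequences, and let $s_j\in[0,1]$. Suppose that $\Gamma^{s_j}_j(\f_j)-h_j\to0$ locally uniformly on $\Xo$, for some uniformly bounded functions $h_j$ on $Y$. Let $\dot\f_j$ be the velocity at $t=1$ of the geodesic from $\psi_j$ to $\f_j$. Then
\[
\limsup_{j\to\infty}\Big(\M_j^{s_j}(\f_j)-\M_j^{s_j}(\psi_j)-\int\dot\f_j\,h_j\,dm_{\f_j}\Big)\le0 .
\]
\end{prop}

\subsection{Second variations}
Let $(\f_t)_{t\in[0,1]}$ be a smooth path in $\K_\e$. Put $V:=\nabla\dot\f$ and $c:=\ddot\f-|d\dot\f|^2$. For a closed invariant form $\theta$ with a moment map, and a weight $\tilde\w$, one has (\cite{La23}, \cite[Section 3.2]{DJL2})
\begin{equation}\label{twist2}
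\frac d{dt}\int\dot\f\,(\Lambda_{\f,\v}\theta+\tilde\w(\mu))\,dm=\int\big(\theta(V,JV)+c\,(\Lambda_{\f,\v}\theta+\tilde\w(\mu))\big)dm .
\end{equation}
For a function $f$ of $(x,t)$, set
\[
\cH(f):=\ddot f-2\la d\dot\f,d\dot f\ra+dd^cf(V,JV).
\]
Then $\cH(\Phi(f))\ge\Phi'(f)\cH(f)$ for every convex function $\Phi$. Applying \eqref{twist2} to $\theta=dd^cf$ gives
\begin{equation}\label{int2}
\frac{d^2}{dt^2}\int f\,dm=\int\big(\cH(f)-\la dc,df\ra\big)dm .
\end{equation}
We have $\dot F=L\dot\f$ and $\ddot F=L\ddot\f-2|\nabla^+d\dot\f|^2+\sum l_{ab}\la d\mu^a,d\dot\f\ra\la d\mu^b,d\dot\f\ra$. Substitute $\ddot\f=c+|d\dot\f|^2$ and use \eqref{bochner}. This gives the first of the two identities
\begin{equation}\label{HF}
\cH(F)=Lc+2|\nabla^-d\dot\f|^2+\rho_\e(V,JV),\qquad\cH(\f)=c-\omega_\e(V,JV),
\end{equation}
and the second is immediate.

\subsection{A truncated energy}
Write $\M_\e^s=\int(F+A\f)\,dm+\mathbf B$. By \eqref{Lu} and \eqref{grad}, $\mathbf B$ has gradient $\Lambda_{\f,\v}\theta+\tilde\w(\mu)$, where $\tilde\w$ is uniformly bounded and
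\[
\theta=(2-s)A\omega_\e-s\rho\ \ge\ A\omega_\e-\rho\ \ge\ 0 .
\]
Let $\Phi$ be a smooth convex function with $0\le\Phi'\le1$ and $\Phi''$ bounded. Let $b$ be a smooth invariant $\delta\omega_0$-psh function on $Y$, with $\delta\ge0$. Define
\[
\widetilde\M(\f):=\int\Phi(G)\,dm+\mathbf B(\f),\qquad G:=F+A\f+b .
\]

\begin{lemma}\label{l:conv}
Let $\psi_j,\f_j\in\K_j$ be uniformly bounded, and let $s_j\in[0,1]$. There are smooth paths in $\K_j$ from $\psi_j$ to $\f_j$, at distance at most $1/j$ from the geodesics in $C^1(Y\times[0,1])$, along which
\[
\limsup_{j\to\infty}\int_0^1\max\Big(0,-\frac{d^2}{dt^2}\widetilde\M\Big)dt\le C\delta .
\]
The constant $C$ does not depend on $\Phi$, $b$ or $\delta$.
\end{lemma}

\begin{proof}
Fix $j$ and let $\f^0$ be the geodesic. For a smooth invariant function $u$ on $Y\times[0,1]$ and $r>0$, the equation
\[
c\,\omega_{\f_t}^n=r\,e^{-u}\nu_j
\]
has a unique smooth solution with the given endpoints. For fixed $u$, it converges to $\f^0$ in $C^1$ as $r\to0$ \cite{Ch,Bl}. We always take $r$ so small that $\f_t$ and $\dot\f_t$ are bounded independently of $j$ and $u$.

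By \eqref{HF}, $\cH(G)\ge Lc+(\rho_j-A\omega_j-\delta\omega_0)(V,JV)$. Also $\theta\ge\Phi'(G)(A\omega_j-\rho)$ and $c\,\Lambda_\f\theta\ge0$. So \eqref{twist2} and \eqref{int2} give
\begin{equation}\label{M2}
\widetilde\M''\ge\int\Phi'(G)\big(Lc-\la dc,dG\ra\big)dm+\int\Phi'(G)(\rho_j-\rho-\delta\omega_0)(V,JV)\,dm-C\int c\,dm .
\end{equation}

For a $(1,1)$-form $\chi$ on $Y$, put
\[
I(\chi):=\int_0^1\!\!\int_Y\big(\chi(V,JV)+c\,\Lambda_\f\chi\big)\,\omega_{\f_t}^n\,dt .
\]
Up to a positive constant, this is the integral of $\chi\wedge(\omega_j+dd^c\f)^n$ over the product of $Y$ with an annulus. If $\chi$ is closed, then \eqref{twist2} with $\v=1$ gives
\begin{equation}\label{bdry}
I(\chi)=n\Big[\int\dot\f\,\chi\wedge\omega_{\f_t}^{n-1}\Big]_{t=0}^{t=1}.
\end{equation}
In particular $I(\omega_0)$ and $I(\omega_Y)$ are at most $C$. We also have $I(-\sigma\omega_Y)\le C$. Indeed, extend the path by $\f_0-Ct$ for $t<0$ and by $\f_1+C(t-1)$ for $t>1$, with $C\ge\sup|\dot\f|$. The extension is $\omega_j$-psh and uniformly bounded over a larger annulus, so the Chern--Levine--Nirenberg inequality applies.

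\smallskip
\emph{The first and last terms of \eqref{M2}.} The equation reads $c=r\,\v(\mu)e^{-F-u}$. Hence $d\log c=-dG+dG_1$, where $G_1:=\log\v(\mu)+(A\f+b-u)$. Integrating by parts, the first term equals
\[
\int(\Phi'+\Phi'')(G)\,c\,\big(|dG|^2-\la dG_1,dG\ra\big)dm\ \ge\ -C_\Phi\int c\,|dG_1|^2dm .
\]
We have $|d\log\v(\mu)|^2\le C\Lambda_Y\omega_\f$, and $\int\Lambda_Y\omega_\f\;\omega_Y^n$ is cohomological. Therefore
\[
\int_0^1\!\!\int c\,(1+|dG_1|^2)\,dm\,dt\le C(j,u)\,r+C\,\|A\f+b-u\|_{C^1}^2\,I(\omega_Y).
\]
Choose $u$ close to $A\f^0+b$ in $C^1$, and then $r$ small. This makes the right side at most $1/j$.

\smallskip
\emph{The middle term.} The form $\delta\omega_0$ contributes at most $C\delta$. Next,
\[
\rho_j-\rho=-\sum a_i\theta_{i,j},\qquad\theta_{i,j}:=\theta_i+dd^c\log(|s_i|^2+\e_j)\ge-\zeta_j\omega_Y,
\]
where $\zeta_j:=C\sum_i\e_j/(|s_i|^2+\e_j)$. Since $0\le\Phi'\le1$,
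\[
\Phi'(G)(\rho_j-\rho)\ge-\chi_j,\qquad\chi_j:=\sum_{a_i>0}a_i(\theta_{i,j}+\zeta_j\omega_Y)+C\zeta_j\omega_Y\ge0 .
\]
It remains to show that $I(\chi_j)\to0$. The functions $\zeta_j/(1-\sigma)$ tend to zero uniformly, so $I(\zeta_j\omega_Y)\to0$. If $a_i>0$, then $E_i$ is exceptional, and
\[
\int\theta_{i,j}\wedge\omega_{\f_t}^{n-1}={\rm const}\int_{E_i}\omega_j^{n-1}\longrightarrow0 .
\]
At $t=0$ and $t=1$, the negative part of the measure $\theta_{i,j}\wedge\omega_{\f_t}^{n-1}$ is at most $\zeta_j\omega_Y\wedge\omega_{\f_t}^{n-1}$, whose mass tends to zero by (P2). So the total variation of this measure tends to zero, and $I(\theta_{i,j})\to0$ by \eqref{bdry}.
\end{proof}

\begin{corollary}\label{c:convex}
For any weights $\v>0$ and $\w$, the functional $\M_{\v,\w}$ is convex along the psh geodesics of $\cE$.
\end{corollary}

\begin{proof}
By Lemma \ref{l:M}(i),(ii) and (P4), it suffices to prove the convexity inequality when the endpoints lie in $\K$. Let $\f^t$ be the geodesic, and let $\f^t_j$ be the geodesic joining the approximations (P3) of the endpoints. Fix $\delta\in(0,1)$. For large $j$, comparing boundary values of subgeodesics gives
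\[
(1-\delta)\f^t+\delta\sigma-C\delta\le\f_j^t,\qquad(1-\delta)\f_j^t+\delta\sigma-C\delta\le\f^t .
\]
So $\f_j^t\to\f^t$ locally uniformly on $\Xo$, and the paths of Lemma \ref{l:conv} converge tamely to $\f^t$ for each $t$. Apply that lemma with $\Phi(x)=x$, $b=0$ and $s_j=1$, and conclude by Lemma \ref{l:M}(iii).
\end{proof}

\subsection{Proof of the slope inequality}

\begin{proof}[Proof of Proposition \ref{p:slope}]
Choose $R$ with $|F+A\f|\le R$ at all $\f_j$ and all $\psi_j$. Take $\Phi$ with $\Phi(x)=x$ for $x\ge-R-1$ and $\Phi'(x)=0$ for $x\le-R-3$. Let $b=b_\delta$ be a regularized maximum of $\delta\sigma$ and $-2R-5$. It is smooth and $\delta\omega_0$-psh, it takes values in $[-2R-5,0]$, and it equals $-2R-5$ near $E$. It tends to zero on $\Xo$ as $\delta\to0$.

The sets $O_\delta:=\{b<-1\}\subset\{\sigma<-1/\delta\}$ are neighbourhoods of $E$. At $\f_j$ and at $\psi_j$, we have $\Phi(G)=G$ outside $O_\delta$, and $\Phi'(G)=0$ outside the compact set $Z_\delta:=\{b\ge-2R-3\}\subset\Xo$. We write $o(1)$ for a quantity that tends to zero when first $j\to\infty$ and then $\delta\to0$.

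By (P1), $\widetilde\M=\M_j^{s_j}+o(1)$ at $\f_j$ and at $\psi_j$. The gradient of $\widetilde\M$ is
\[
\widetilde\Gamma=L\big(\Phi(G)+\Phi'(G)\big)+A\Phi'(G)+\Lambda_{\f,\v}\theta+\tilde\w(\mu).
\]
By Lemma \ref{l:conv} and Taylor's formula, it is enough to prove that $\int|\widetilde\Gamma-h_j|\,dm=o(1)$ at $\f_j$.

Outside $O_\delta$ we have $\widetilde\Gamma=\Gamma_j^{s_j}+Lb$. Put $H:=F+A\f$. On any compact subset of $\Xo$, for $j$ large, the hypothesis gives $|LH|\le C(1+\Lambda_\f\omega_j)$, with $C$ independent of the compact set. Hence
\begin{align*}
\int|\widetilde\Gamma-h_j|\,dm\le o(1)&+C\int_Y(|Lb|+|db|^2)\,dm\\
&+C\int_{O_\delta}(1+\Lambda_\f\omega_j)\,dm+C\int_{O_\delta\cap Z_\delta}|dH|^2dm .
\end{align*}
We have $Lb\ge-C\delta(1+\Lambda_\f\omega_j)$ and $\int Lb\,dm=0$. So $\int|Lb|\,dm$ and $\int|db|^2dm=-\int b\,Lb\,dm$ are $O(\delta)$. The second integral is $O(\delta)$ by (P2).

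For the third integral, consider the cutoff function
\begin{equation}\label{cutoff}
\eta:=1+\frac{b}{2R+5}\in C_c^\infty(\Xo),\qquad0\le\eta\le1,\qquad dd^c\eta\ge-\delta\omega_0 .
\end{equation}
Integrating $\eta^2H\,LH$ by parts gives, for $j$ large,
\[
\int\eta^2|dH|^2dm\le C\int\big(|d\eta|^2+\eta^2|LH|\big)dm\le C,
\]
with $C$ independent of $\delta$. Since $\f_j$ converges in $C^3_{\rm loc}(\Xo)$, the limit satisfies $\int_{\Xo}|dH|^2dm<\infty$. So the third integral is $o(1)$.
\end{proof}

\section{Existence of a penalized solution}\label{s:degree}

In this section we assume that $\M$ is bounded below. Fix $\psi\in\K$, with approximations $\psi_\e$ as in (P3), and fix $\delta\in(0,1)$. Let $g(x):=\delta\tanh(x/\delta)$, so that $|g|\le\delta$ and $xg(x)\ge\delta|x|-\delta^2$. For $\f\in\K_\e$, let $\dot\f$ be the velocity at $t=1$ of the geodesic from $\psi_\e$ to $\f$. It lies between the minimum and the maximum of $\f-\psi_\e$. Adding a constant to $\f$ adds the same constant to $\dot\f$.

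We call a sequence $\f_j\in\K_j$ \emph{almost critical}, with parameters $s_j\in[0,1]$, if
\[
\int g(\dot\f_j)\,\omega_{\f_j}^n=0\qquad\text{and}\qquad\Gamma_j^{s_j}(\f_j)+s_j\frac{g(\dot\f_j)}{\v(\mu_{\f_j})}\longrightarrow0\quad\text{uniformly on }Y .
\]

\begin{prop}\label{p:pen}
There is an admissible almost critical sequence with $s_j=1$. Its limit $\f$ satisfies
\[
\M(\f)+C^{-1}\delta\,d_1(\psi,\f)\le\M(\psi)+C\delta^2,
\]
where $C$ does not depend on $\psi$ or $\delta$.
\end{prop}

\subsection{An a priori bound for the entropy}

\begin{lemma}\label{l:ent}
There is $K_0=K_0(\psi,\delta)$ such that every almost critical sequence with bounded entropy satisfies $\limsup\Ent_j(\f_j)\le K_0$.
\end{lemma}

\begin{proof}
By \eqref{grad}, the sequence satisfies \eqref{hyp} for some $K$. So $\osc\f_j$ is bounded. Since $\dot\f_j$ vanishes somewhere, $\f_j$ is bounded. By Theorem \ref{t:esti}, any subsequence has a further subsequence that is admissible, with a limit $\f$, and along which $s_j\to s$. By (P4),
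\[
\liminf\int\dot\f_j\,g(\dot\f_j)\,\omega_{\f_j}^n\ge C^{-1}\delta\,d_1(\psi,\f)-C\delta^2 .
\]
Proposition \ref{p:slope} and Lemma \ref{l:M}(iii) now give
\begin{equation}\label{energy}
s\big(\M(\f)+C^{-1}\delta\,d_1(\psi,\f)\big)+(1-s)\Ent(\f)\le s\M(\psi)+(1-s)C_\psi+C\delta^2,
\end{equation}
where $C_\psi:=\sup_\e\Nb_\e(\psi_\e)<\infty$.

We have $\M(\f)\ge\inf\M$. By \eqref{Rlin} we also have $\M(\f)\ge\Ent(\f)-C'(1+d_1(\psi,\f))$. A convex combination of these two bounds shows that the bracket in \eqref{energy} is at least $c_1\Ent(\f)-c_2$, where $c_1>0$ and $c_2$ depend only on $\psi$ and $\delta$. This bounds $\Ent(\f)=\lim\Ent_j(\f_j)$ in terms of $\psi$ and $\delta$.
\end{proof}

\subsection{The degree argument}

\begin{proof}[Proof of Proposition \ref{p:pen}]
Fix a small $\e$. In the Banach space of invariant $C^3$ functions with $\int\f\,\omega_Y^n=0$, consider the bounded open set
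\[
\mathcal U:=\{\f:\ \|\f\|_{C^3}<R,\ \ \omega_\f>R^{-1}\omega_Y,\ \ \Ent_\e(\f)<K\}.
\]
The constant $K>K_0$ will not depend on $\e$, while $R$ will.

\smallskip
\emph{Step 1: the right side.} The velocity $\dot\f$ is defined for all $\f\in\overline{\mathcal U}$, and $\|\dot\f'-\dot\f\|_{\infty}\le C_R\|\f'-\f\|_{C^2}$. To see this, let $\kappa$ be a large multiple of $\|\f'-\f\|_{C^2}$; we may assume $\kappa<1$. Then $\f'=(1-\kappa)\f+\kappa u$, where $u$ is $\omega_\e$-psh and bounded in terms of $R$. The same convex combination of the geodesics from $\psi_\e$ to $\f$ and to $u$ is a subgeodesic ending at $\f'$. Hence $\dot\f'\le(1-\kappa)\dot\f+\kappa\dot u\le\dot\f+C_R\kappa$, and the claim follows by symmetry. Since $\dot\f$ is continuous for smooth $\f$, it is continuous for every $\f\in\overline{\mathcal U}$.

Let $a(\f)\in\R$ be determined by $\int g(\dot\f+a(\f))\,\omega_\f^n=0$. As $\overline{\mathcal U}$ is relatively compact in $C^2$, the functions $g(\dot\f+a(\f))$ form a relatively compact subset of $C^0(Y)$. Apply to them the heat operator of $\omega_Y$ for a fixed short time. We obtain a continuous map $\f\mapsto g_\f\in C^\infty(Y)^\T$ such that
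\[
\|g_\f-g(\dot\f+a(\f))\|_\infty\le\e\quad\text{on }\overline{\mathcal U}.
\]
Define a function $H_\f$ and a constant $k_\f$ by
\[
LH_\f=\Lambda_{\f,\v}\rho-\frac{\w(\mu)+g_\f}{\v(\mu)}-k_\f,\qquad\int H_\f\,\omega_Y^n=0 .
\]
Then $|k_\f|\le C(|\kappa_\e|+\e)$, which tends to zero with $\e$ by Lemma \ref{l:inv}.

\smallskip
\emph{Step 2: the homotopy.} For $s,r\in[0,1]$, let $T_{s,r}(\f)$ be the normalized solution $\f'$ of
\[
\omega_{\f'}^n={\rm const}\cdot\Big(\frac{e^{sH_\f+(1-s)A\f}}{\v(\mu_\f)}\Big)^r\nu_\e .
\]
The logarithm of the density on the right is bounded in $C^2$ and depends continuously on $(s,r,\f)$. By Yau's theorem and the Evans--Krylov and Schauder estimates, $\f'$ is bounded in $C^{3,1/2}$. So $T$ is a continuous compact map on $[0,1]^2\times\overline{\mathcal U}$. Its fixed points are smooth, by bootstrapping. We first move $r$ from $0$ to $1$ with $s=0$, and then $s$ from $0$ to $1$ with $r=1$.

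On the first leg, a fixed point solves $\v(\mu)^r\omega_\f^n={\rm const}\cdot e^{rA(\f-\sup\f)}\nu_\e$. The constant is uniformly bounded, by Jensen's inequality and (P1). So the entropy is bounded independently of $\e$, $K$ and $R$, and we fix $K>K_0$ larger than this bound. By \eqref{Lu}, the fixed point satisfies \eqref{hyp} for the weight $\v^r$.

On the second leg, a fixed point has $F=sH_\f+(1-s)A\f+{\rm const}$. Therefore
\begin{equation}\label{fixed}
\Gamma_\e^s(\f)=-s\big(g_\f/\v(\mu)+k_\f\big),
\end{equation}
and \eqref{hyp} holds again, with a constant independent of $R$.

By the last assertion of Theorem \ref{t:esti}, we can choose $R=R(\e)$ so large that all these fixed points satisfy $\|\f\|_{C^3}<R$ and $\omega_\f>R^{-1}\omega_Y$. In particular, the value of the constant map $T_{0,0}$ lies in $\mathcal U$. A fixed point on $\partial\mathcal U$ must belong to the second leg and have $\Ent_\e(\f)=K$. If such points existed along a sequence $\e_j\to0$, then by \eqref{fixed} the potentials $\f_j+a(\f_j)$ would be almost critical, contradicting Lemma \ref{l:ent}.

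\smallskip
\emph{Step 3: conclusion.} For small $\e$, the Leray--Schauder degree of $\mathrm{Id}-T_{1,1}$ on $\mathcal U$ thus equals that of $\mathrm{Id}-T_{0,0}$, which is $1$. The resulting fixed points, translated by $a(\f)$, form an almost critical sequence with $s_j=1$ and bounded entropy. As in Lemma \ref{l:ent}, a subsequence is admissible. The required inequality is \eqref{energy} with $s=1$.
\end{proof}

\section{Regularity, uniqueness and coercivity}\label{s:proof}

\subsection{Minimizers are solutions}

\begin{prop}\label{p:reg}
If $\f_*\in\cE$ minimizes $\M$, then $\omega_{\f_*}$ is a $(\v,\w)$-cscK metric. The bounds for $\f_*$ and $F$ on $Y$, and for $\f_*$ in $C^k_{\rm loc}(\Xo)$, depend only on an upper bound for $d_1(0,\f_*)$.
\end{prop}

\begin{proof}
For $\delta\in(0,1)$, Lemma \ref{l:M}(i) gives $\psi\in\K$ with $d_1(\psi,\f_*)\le\delta$ and $\M(\psi)\le\M(\f_*)+\delta^2$. Let $\f_j^\delta\to\f^\delta$ be the sequence given by Proposition \ref{p:pen}. Since $\M(\f^\delta)\ge\M(\f_*)$, we get
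\[
d_1(\f^\delta,\f_*)\le C\delta,\qquad\M(\f^\delta)\le\M(\f_*)+C\delta^2 .
\]
By \eqref{Rlin}, $\Ent(\f^\delta)$ is bounded in terms of $d_1(0,\f_*)$. The same is then true of $\Ent_j(\f_j^\delta)$ for large $j$, by Lemma \ref{l:M}(iii).

So the bounds of Theorem \ref{t:esti} hold for $\f^\delta$, uniformly in $\delta$. Moreover
\[
|LF-\Lambda_{\f^\delta,\v}\rho+(\w/\v)(\mu)|\le C\delta\quad\text{almost everywhere on }\Xo .
\]
Let $\delta\to0$. The limit $\f_*$ satisfies the same bounds and solves
\[
\v(\mu)\,\omega_{\f_*}^n=e^F\nu,\qquad LF=\Lambda_{\f_*,\v}\rho-(\w/\v)(\mu)
\]
on $\Xo$. The Schauder estimates, applied alternately to the two equations, give smoothness and the local $C^k$ bounds. We conclude by \eqref{scal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:exi}]
Coercivity and Lemma \ref{l:M}(i) show that $\M$ is bounded below. So it is $\G$-invariant by Lemma \ref{l:inv}. By coercivity again, there is a minimizing sequence that is bounded for $d_1$. Lemma \ref{l:M}(ii) gives a minimizer, and Proposition \ref{p:reg} applies to it.
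\end{proof}

\subsection{Solutions are minimizers}

\begin{proof}[Proof of Theorem \ref{t:main}(i)]
One implication is Proposition \ref{p:reg}. Conversely, let $\omega_\f$ be a $(\v,\w)$-cscK metric. We construct an admissible sequence that converges to $\f$ in $C^\infty_{\rm loc}(\Xo)$.

Let $Z_j$ be an exhaustion of $\Xo$ by invariant compact sets. If $\e_j\to0$ fast enough, there are smooth invariant functions $f_j$ on $Y$, uniformly bounded above and away from zero, such that $f_j\nu_j=e^{-\f}(\omega_j+dd^c\f)^n$ on $Z_j$. Here we use that $\f$ and $\log(\omega_\f^n/\nu)$ are bounded. By the Aubin--Yau theorem, there is $\f_j\in\K_j$ with $\omega_{\f_j}^n=e^{\f_j}f_j\nu_j$. The maximum principle, applied to the difference of $\f_j$ and a sequence from (P3), shows that $\f_j$ is uniformly bounded. Hence so is $F_j$. On $Z_j$ we have
\begin{equation}\label{local}
(\omega_j+dd^c\f_j)^n=e^{\f_j-\f}(\omega_j+dd^c\f)^n .
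\end{equation}

Fix $\delta\in(0,1/2)$. For large $j$, the functions $(1-\delta)\f+\delta\sigma-\f_j$ and $(1-\delta)\f_j+\delta\sigma-\f$ attain their maxima in the interior of $Z_j$. At the first maximum, $\omega_{\f_j}\ge(1-\delta)(\omega_j+dd^c\f)$. At the second, $\omega_j+dd^c\f\ge(1-\delta)\omega_{\f_j}$ once $\e_j\le\delta$. By \eqref{local}, both maxima are at most $C\delta$. So $\f_j\to\f$ locally uniformly on $\Xo$.

Savin's theorem \cite{Sa} says the following: if an elliptic equation is smooth and uniformly elliptic near a smooth solution, then any solution sufficiently close to it in $C^0$ satisfies interior $C^{2,\alpha'}$ bounds. We apply it to \eqref{local}, of which $\f$ is a solution. With the Schauder estimates, it gives $\f_j\to\f$ in $C^\infty_{\rm loc}(\Xo)$.

By \eqref{scal}, $\Gamma_j^1(\f_j)\to0$ locally uniformly on $\Xo$. Proposition \ref{p:slope}, with $h_j=0$, gives $\M(\f)\le\M(\psi)$ for every $\psi\in\K$. By Lemma \ref{l:M}(i), $\f$ is a minimizer.
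\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{t:main}(ii)]
Let $\f_0,\f_1$ be two solutions, and let $\f_t$ be the geodesic between them. It satisfies $|\f_t-\f_{t'}|\le C|t-t'|$. By part (i) and Corollary \ref{c:convex}, each $\f_t$ is a minimizer. So it satisfies the conclusion of Proposition \ref{p:reg}, uniformly in $t$.

\smallskip
\emph{Step 1: the geodesic is smooth on $\Xo$.} The difference $\f_t-\f_{t'}$ solves a homogeneous linear elliptic equation of order four, obtained by linearizing \eqref{wcsck} along a segment. Its coefficients are locally uniformly smooth. By interior estimates, $t\mapsto\f_t$ is Lipschitz with values in $C^k_{\rm loc}(\Xo)$ for every $k$. Mollifying in $t$, we see that the homogeneous Monge--Amp\`ere equation reads $\ddot\f=|d\dot\f|^2$ in the sense of distributions. Iterating this identity shows that $\f$ is smooth on $\Xo\times[0,1]$.

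\smallskip
\emph{Step 2: the field $V=\nabla\dot\f$ is holomorphic.} Let $0<c_0<\min\v$. By \eqref{linear},
\[
\M_{\v,\w}=\M_{\v-c_0,\w}+c_0\M_{1,0}+{\rm const}.
\]
The left side is constant along $\f_t$, and both terms on the right are convex. So the unweighted energy $\M_{1,0}$ is affine along $\f_t$.

View $\f$ as a function on $Y\times\Sigma$, with $\Sigma$ an annulus, and put $\Omega:=\omega_0+dd^c\f$ and $F^0:=\log(\omega_{\f_t}^n/\nu)$. On $\Xo\times\Sigma$ consider the form
\[
\Theta:=F^0\,\Omega^n-\f\,\rho\wedge\sum_{k=0}^{n-1}\Omega^k\wedge\omega_0^{n-1-k}.
\]
Its fibre integral is $\M_{1,0}(\f_t)$. Since $F^0$ and $\f$ are bounded, $\pm\Theta\le C\mathcal T$, where $\mathcal T:=(\Omega+\omega_0)^n$. We have $dd^c\Theta=(dd^cF^0-\rho)\wedge\Omega^n$. By \eqref{HF}, with $\v=1$, $\e=0$ and $c=0$, this is $|\nabla^-d\dot\f|^2$ times a positive volume form.

Let $\chi$ be the square of a smooth function of $t$ with compact support in $(0,1)$. Let $\eta$ be the cutoff function \eqref{cutoff}, with any fixed $R$. Then
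\begin{equation}\label{ibp}
\int\chi\eta\,dd^c\Theta=\int\eta\,dd^c\chi\wedge\Theta+\int\chi\,dd^c\eta\wedge\Theta+2\int d\chi\wedge d^c\eta\wedge\Theta .
\end{equation}
We let $\delta\to0$. The current $\mathcal T$ is closed and has no mass on $E\times\Sigma$. So the first term tends to a multiple of $\int\chi''\,\M_{1,0}(\f_t)\,dt=0$. The second is bounded in absolute value by
\[
C\int\chi\,(dd^c\eta+2\delta\omega_0)\wedge\mathcal T=C\int(\eta-1)\,dd^c\chi\wedge\mathcal T+O(\delta)\longrightarrow0 .
\]
Similarly, $d\eta\wedge d^c\eta\le\frac12dd^c(1-\eta)^2+dd^c\eta+\delta\omega_0$ implies $\int\chi\,d\eta\wedge d^c\eta\wedge\mathcal T\to0$. So the third term of \eqref{ibp} tends to zero, by the Cauchy--Schwarz inequality.

We conclude that $\nabla^-d\dot\f=0$ on $\Xo$, that is, $V$ is real holomorphic. It does not depend on $t$, because $\partial_tV=\nabla|V|^2-2\nabla^+d\dot\f(V)=2\nabla^-d\dot\f(V)=0$.

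\smallskip
\emph{Step 3: the flow of $V$.} The finiteness of $\int\chi\,\omega_0\wedge\Omega^n$ shows that $\omega_0(V,JV)\in L^1(\nu)$. As $B$ is effective, $V$ is locally $L^2$ on $X_{\rm reg}$. So it extends holomorphically across $B$, and then to $X$ by normality. Its flow $\gamma_t\in\Aut^0(X)$ commutes with $\T$.

The Lie derivative of $\omega_{\f_t}$ along $V$ is $dd^c\dot\f=\partial_t\omega_{\f_t}$. Hence $\omega_{\f_t}=\gamma_t^*\omega_{\f_0}$ at all points whose trajectory over $[0,1]$ stays in $\Xo$. These points form an open set of full measure. Both volume forms $\omega_{\f_t}^n$ and $\omega_{\f_0}^n$ are comparable to $\nu$, so $\gamma_t^*\nu$ is comparable to $\nu$. This forces $\gamma_t^*B=B$. Thus $\gamma_t\in\Aut^0(X,B)$, and $\omega_{\f_t}=\gamma_t^*\omega_{\f_0}$.

Let $\beta$ be the real part of a holomorphic $1$-form on $Y$. Then $\beta(V)$ is constant, and
\[
\beta(V)\int\eta\,\omega_{\f_t}^n=n\int\eta\,\beta\wedge d^c\dot\f\wedge\omega_{\f_t}^{n-1}=-n\int\dot\f\,\beta\wedge d^c\eta\wedge\omega_{\f_t}^{n-1}.
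\]
The right side tends to zero with $\delta$, since $\dot\f$ is bounded and $\int d\eta\wedge d^c\eta\wedge\omega_{\f_t}^{n-1}=O(\delta)$. So $V$ acts trivially on the Albanese torus, and $\gamma_t\in\Aut^\T$.

\smallskip
\emph{Step 4: the case of a maximal torus.} The field $JV$ is holomorphic and Hamiltonian, hence Killing, on $(\Xo,\omega_{\f_0})$. The isometry group of a connected Riemannian manifold acts properly \cite[Chapter I, \S4]{KN}. It is therefore compact when the volume is finite. So there are $t_k\to\infty$ such that $\exp(t_kJV)\to\mathrm{Id}$ locally uniformly on $\Xo$.

The graphs of these maps in $Y\times Y$ have the same volume as the diagonal. By Bishop's theorem they subconverge to a cycle of that volume. This cycle contains the diagonal, so it equals the diagonal. Thus $\exp(t_kJV)\to\mathrm{Id}$ uniformly on $Y$. A one-parameter subgroup of a Lie group that is not properly embedded has compact closure. So $\T$ and the flow of $JV$ lie in a compact torus of $\Aut_\red(X,B)$. If $\T$ is maximal, then $JV\in\mathfrak t$ and $\gamma_t\in\TC$.
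\end{proof}

\subsection{Existence implies coercivity}

\begin{proof}[Proof of Theorem \ref{t:main}(iii)]
One implication is Theorem \ref{t:exi}. For the other we follow Darvas--Rubinstein \cite{DR}. Let $\G=\Aut^\T$, or $\G=\TC$ if $\T$ is maximal, and suppose that a solution $\f_0$ exists. By (i), $\M$ is bounded below, so it is invariant under $\G$ and under constants. We may work with potentials of zero Monge--Amp\`ere energy. They form a geodesically convex set, on which $\G$ acts by isometries. Put $d_\G(\f):=\inf_{\gamma\in\G}d_1(\f_0,\gamma\cdot\f)$.

If $\M$ is not $\G$-coercive, there are $\f_k$ with $d_\G(\f_k)\ge2$ and $(\M(\f_k)-\M(\f_0))/d_\G(\f_k)\to0$. By invariance we may assume $d_1(\f_0,\f_k)\le d_\G(\f_k)+\frac12$. Let $u_k$ be the point at distance $1$ from $\f_0$ on the geodesic to $\f_k$. Then $d_\G(u_k)\ge\frac12$, and $\M(u_k)\to\M(\f_0)$ by Corollary \ref{c:convex}. By Lemma \ref{l:M}(ii), a subsequence converges to a minimizer $u$ with $d_\G(u)\ge\frac12$. This contradicts (i) and (ii).
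\end{proof}

\section{Applications}\label{s:app}

\subsection{The Yau--Tian--Donaldson correspondence}
We use the following result, and refer to \cite{FHX} for the definition of stability.

\begin{theorem}[{\cite[Appendix A]{FHX}}]\label{t:fhx}
Let $(X,\mathcal L)$ be a polarized klt variety, $\T$ a maximal torus, and $\v>0$, $\w$ smooth weights. Then $(X,\mathcal L)$ is $(\v,\w)$-weighted $\TC$-uniformly K-stable if and only if the weighted Mabuchi functional is $\TC$-coercive.
\end{theorem}

\begin{proof}[Proof of Corollary \ref{c:ytd}]
The functional in Theorem \ref{t:fhx} agrees with $\M_{\v,\w}$ up to normalization. Indeed, the entropy terms are the same. The energy terms are $d_1$-continuous, and they are given by the same integral on smooth potentials, which are dense in the polarized case. By Lemma \ref{l:M}(i), coercivity on $\K$ is equivalent to coercivity on $\cE$. It can be expressed with $d_1$ or with Aubin's functional $J$ \cite{DR,Da17}. The corollary now follows from Theorems \ref{t:fhx} and \ref{t:main}.
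\end{proof}

\subsection{Openness with respect to the weights}

\begin{proof}[Proof of Corollary \ref{c:open}]
Suppose that a $(\v,\w)$-cscK metric exists. Then $(\v,\w)\in\mathcal F$ by Theorem \ref{t:main}(i) and Lemma \ref{l:inv}. By Theorem \ref{t:main}(iii), $\M_{\v,\w}$ is $\TC$-coercive, with some slope $\lambda>0$.

Fix a small $\delta>0$, and let $(\v',\w')\in\mathcal F$ be close to $(\v,\w)$. Then $\v'':=\v'-(1-\delta)\v$ is positive. With $\w'':=\w'-(1-\delta)\w$, we have $\|\v''\|_{C^1}+\|\w''\|_{C^0}\le C\delta$. The entropy term of $\M_{\v'',\w''}$ is bounded below. So \eqref{linear} and \eqref{Rlin} give
\[
\M_{\v',\w'}(\f)\ge(1-\delta)\M_{\v,\w}(\f)-C\delta\,d_1(0,\f)-C' .
\]
Apply this to $\gamma\cdot\f$, where $\gamma\in\TC$ almost minimizes $d_1(0,\gamma\cdot\f)$. Both energies are $\TC$-invariant, so $\M_{\v',\w'}$ is $\TC$-coercive as soon as $C\delta<(1-\delta)\lambda$. We conclude by Theorem \ref{t:exi}.
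\end{proof}

\end{document}
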